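# Absolutely continuous spectrum and scattering theory for Anosov quotients of higher rank symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a sharp orbit-counting bound for Anosov subgroups Γ of a higher rank semisimple Lie group G, and more generally for transverse subgroups. Outside an explicit list of parabolic types, it implies that the Laplacian of Γ\G/K has purely absolutely continuous spectrum. For simple G of rank at least three, with two further exceptions, we obtain a complete Plancherel theorem by Eisenstein series and continue the resolvent to a strip independent of Γ. For Borel Anosov subgroups of such G, the joint spectral density continues meromorphically to all complex spectral parameters.

## 1. Introduction

Scattering theory on convex cocompact quotients of rank one symmetric spaces is well understood [MM, BO]. Mazzeo and Vasy [MV1] treated products of asymptotically hyperbolic manifolds as a first step towards a geometric scattering theory in higher rank. The resolvent of a globally symmetric space was then continued in [MV2, St]. The higher rank counterparts of convex cocompact groups are Anosov groups. Their quotients in general admit neither separation of variables nor a transitive symmetry group. This paper develops their spectral and scattering theory.

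### Setting

Let $G$ be a connected semisimple Lie group with finite centre, no compact factors, and real rank $r\ge2$. Give $X=G/K$ an invariant metric and put $o=eK$. We use the following standard notation.

- $\mathfrak a\cong\mathfrak a^*$ is a Cartan subspace and $\mathfrak a^+$ the closed positive chamber.
- $\Sigma$ is the restricted root system, with multiplicities $m_\beta$, simple roots $\Pi$ and fundamental weights $\omega_\alpha$. We put $\rho=\frac12\sum_{\beta>0}m_\beta\beta$.
- $W$ is the Weyl group, $\iota=-w_0$ the opposition involution, and $\mu:G\to\mathfrak a^+$ the Cartan projection.

Let $\theta\subset\Pi$ be nonempty and $\iota$-invariant. Let $P_\theta$ be the standard parabolic subgroup whose Levi factor $L_\theta$ has simple roots $\Pi\setminus\theta$. In $G/P_\theta$ put $x_+=P_\theta$ and $x_-=w_0P_\theta$. A pair of flags is *transverse* if it lies in the $G$-orbit of $(x_+,x_-)$.

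For a discrete subgroup $\Gamma$, write $\gamma=k_\gamma e^{\mu(\gamma)}l_\gamma$ with $k_\gamma,l_\gamma\in K$. The group is **$\theta$-transverse** if:

- $\alpha(\mu(\gamma))\to\infty$ as $\gamma\to\infty$, for every $\alpha\in\theta$;
- distinct points of the limit set $\Lambda=\{\lim k_{\gamma_n}x_+:\gamma_n\to\infty\}$ are transverse.

A finitely generated subgroup is **$\theta$-Anosov** if $\alpha(\mu(\gamma))\ge c|\gamma|-C$ for $\alpha\in\theta$, where $|\gamma|$ is word length. It is *Borel Anosov* if $\theta=\Pi$. Anosov groups are word hyperbolic and transverse [KLP1, BPS]. Relatively Anosov groups, and all subgroups of transverse groups, are also transverse.

Throughout, $\Gamma$ is torsion-free, $M=\Gamma\backslash X$, and $\Delta\ge0$ is the Laplacian of $M$. Zariski density is never assumed. Put
$$n_\Gamma(H)=\#\{\gamma\in\Gamma:|\mu(\gamma)-H|\le1\},\qquad H\in\mathfrak a^+.$$
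The directional growth rate of this function is Quint's growth indicator $\psi_\Gamma$.

### Previous results

Lutsko, Weich and Wolf [LWW], extending Edwards and Oh [EO], proved that $L^2(\Gamma\backslash G)$ is tempered if and only if $\psi_\Gamma\le\rho$. This inequality is known:

- for Hitchin groups and for Borel Anosov subgroups of products of rank one groups [KMO, EO];
- for Anosov groups with small limit set [DKO];
- for Borel Anosov groups when $\Sigma\ne A_2$ [LWW];
- for $\theta$-Anosov groups when $\theta$ has at least two $\iota$-orbits (Wolf [Wo]).

It can fail when $\theta$ is a single orbit [FO].

Less is known about the nature of the spectrum. Under broad hypotheses its bottom is not an eigenvalue [EO, EFLO]. Weich and Wolf [WW] excluded tempered *joint* $L^2$-eigenfunctions of the invariant differential operators on large classes of Anosov quotients. These results exclude neither embedded eigenvalues of $\Delta$ alone nor singular continuous spectrum.

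Guedes Bonthonneau, Lefeuvre and Weich [GLW] recently constructed dynamical resonances for Anosov groups and continued their Poincaré series. They describe a theory of joint quantum resonances on noncompact higher rank quotients as "entirely absent".

### New results

Put $\zeta_\alpha=\omega_\alpha+\omega_{\iota\alpha}$. For an open Weyl chamber $\mathfrak c$, let $\rho_{\mathfrak c}\in W\rho$ be the half sum, with multiplicities, of the roots positive on $\mathfrak c$. Call $\mathfrak c$ **admissible** if it meets the half-space $\{\zeta_\alpha>0\}$ for some $\alpha\in\theta$.

**Theorem A.** *Let $\Gamma$ be $\theta$-transverse. There is $C$ such that, for every admissible chamber $\mathfrak c$,*
$$n_\Gamma(H)\le C\,e^{(\rho+\rho_{\mathfrak c})(H)}\qquad(H\in\mathfrak a^+).$$

Call $\theta$ **exceptional** if $\theta=\{\alpha,\iota\alpha\}$ and $\zeta_\alpha$ is proportional to a root. For simple $G$ the exceptional sets are as follows, in Bourbaki's numbering.

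| $\Sigma$ | exceptional $\theta$ |
|---|---|
| $A_r$ | $\{\alpha_1,\alpha_r\}$ |
| $B_r,\ C_r,\ BC_r,\ G_2$ | $\{\alpha_1\}$, $\{\alpha_2\}$ |
| $D_r\ (r\ge4),\ E_6$ | $\{\alpha_2\}$ |
| $E_7$ | $\{\alpha_1\}$ |
| $E_8$ | $\{\alpha_8\}$ |
| $F_4$ | $\{\alpha_1\}$, $\{\alpha_4\}$ |

We say that $\Gamma$ has **gap** $\varepsilon>0$ if $n_\Gamma(H)\le Ce^{\rho(H)-\varepsilon|H|}$.

**Theorem B.** *Let $\Gamma$ be $\theta$-transverse, with $\theta$ not exceptional.*

1. *$L^2(\Gamma\backslash G)$ is tempered, and $\Delta$ has purely absolutely continuous spectrum.*
2. *$\Gamma$ has a gap depending only on $X$ if $\theta$ has at least three $\iota$-orbits. The same holds whenever $G$ is simple and $r\ge3$, except possibly in these two cases:*
   - *(i) $\Sigma=D_r$, including $D_3=A_3$, and $\theta$ is the vector node or, for $r=4$, a triality image of it;*
   - *(ii) $\Sigma$ is $B_3$, $C_3$ or $BC_3$, $\theta=\{\alpha_3\}$, and $\rho$ is proportional to $(3,2,1)$.*

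Let $B$ be the Furstenberg boundary, with $K$-invariant probability measure $db$. Let $A(x,b)\in\mathfrak a$ be Helgason's horocycle bracket and $\mathbf c$ the Harish-Chandra function. Define
$$e_{\lambda,b}(x)=e^{(i\lambda+\rho)(A(x,b))},\qquad \varphi_\lambda(x,y)=\int_Be_{\lambda,b}(x)\,e_{-\lambda,b}(y)\,db,$$
$$E_\lambda(x,b)=\sum_{\gamma\in\Gamma} e_{\lambda,b}(\gamma x),\qquad \Phi_\lambda(x,y)=\sum_{\gamma\in\Gamma}\varphi_\lambda(\gamma x,y).$$
Thus $\varphi_\lambda(ho,go)=\varphi_\lambda(g^{-1}h)$ is the spherical function. We normalize $d\lambda$ so that $dm=|\mathbf c(\lambda)|^{-2}d\lambda$ on $\mathfrak a^+$ is the Plancherel measure of $X$.

**Theorem C.** *Suppose $\Gamma$ has gap $\varepsilon$.*

1. *Up to null sets, $\Gamma$ has a fundamental domain $D\subset B$. For $|\operatorname{Im}\lambda|<\varepsilon$ the series $\Phi_\lambda$ converges and is holomorphic in $\lambda$. The same holds for $E_\lambda(\cdot,b)$, for almost every $b$.*
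2. *The transform $\mathcal Ff(\lambda,b)=\int_Mf(x)\overline{E_\lambda(x,b)}\,dx$ extends to a unitary isomorphism*
$$L^2(M)\longrightarrow L^2(\mathfrak a^+\times D,\ dm\,db).$$
*It diagonalizes all invariant differential operators and takes $\Delta$ to $|\lambda|^2+|\rho|^2$.*
3. *For real $\lambda$ and $w\in W$, there is a unique unitary scattering operator $S_w(\lambda)$ on $L^2(D)$ with $S_w(\lambda)E_\lambda(x,\cdot)=E_{w\lambda}(x,\cdot)$ for all $x$.*
4. *Let $\varepsilon'=\min(\varepsilon,\varepsilon_X)$, where $\varepsilon_X>0$ depends only on $X$. For $f_1,f_2\in C_c^\infty(M)$, the function $\langle(\Delta-|\rho|^2-z^2)^{-1}f_1,f_2\rangle$ continues holomorphically from $\operatorname{Im}z>0$ to $\{\operatorname{Im}z>-\varepsilon'\}\setminus i(-\varepsilon',0]$. If $r$ is odd, no slit is needed.*

In particular, $\Phi_\lambda\,dm(\lambda)$ is the kernel of the joint spectral measure of $M$.

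**Theorem D.** *If $\Gamma$ is Borel Anosov and has gap $\varepsilon$, then $\Phi_\lambda(x,y)$ continues meromorphically to $\mathfrak a^*_{\mathbb C}$, with local denominators independent of $x,y$. Its polar set is $W$-invariant, avoids $\{|\operatorname{Im}\lambda|<\varepsilon\}$, and is nonempty if $\Gamma$ is infinite.*

This polar set is a natural set of joint quantum resonances of $M$.

### Scope and sharpness

All four theorems apply to **every torsion-free Borel Anosov subgroup of a simple group of rank at least three**. Theorems A–C apply to every torsion-free $P_k$-Anosov subgroup of $\mathrm{SL}_d(\mathbb R)$ with $d\ge5$ and $2\le k\le d-2$. For that class even temperedness is new.

Theorem B(1) covers all Borel Anosov quotients of $\mathbb H^{k_1+1}\times\mathbb H^{k_2+1}$, the model space of [MV1]. There $n_\Gamma(t_1,t_2)\le C\min_je^{\delta_jt_j}$, where $\delta_j\le k_j$ are the critical exponents of the two convex cocompact projections. If one projection is not cocompact, its exponent is less than $k_j$. Then $\Gamma$ has a gap, and Theorems C and D apply.

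Some exceptions are unavoidable. Let $\Gamma$ be a cocompact lattice in $\mathrm{SO}_0(p,1)\subset\mathrm{SO}_0(p,q)$, with $p\ge q\ge2$ and $p\ge3$. It is $\{\alpha_1\}$-Anosov, and $n_\Gamma(te_1)$ grows like $e^{(p-1)t}$. A chamber on which $0<\eta_1<|\eta_j|$ for all $j\ge2$ gives exactly this exponent in Theorem A. Since $\rho(e_1)=(p+q-2)/2$, temperedness fails for $p>q$ and the gap fails for $p=q$.

For exceptional $\theta$ we prove only Theorem A, together with Theorems C and D for groups known to have a gap. In particular, we do not settle the temperedness conjecture of [KMO] for $\mathrm{SL}_3(\mathbb R)$.

**Sources of ideas.** The key step is the packing argument of §2. It is inspired by the slim thickenings of Kapovich, Leeb and Porti [KLP2] and the anisotropic shadows of [PSW]. Section 5 adapts the classical averaging method for rank one groups of small exponent. Section 6 uses transfer operators in the manner of [Ru, PS]. Standard facts on spherical analysis are taken from [H1, Ch. IV] and [H2, Ch. III].

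## 2. Proof of Theorem A

Choose $\alpha\in\theta$ and $\eta\in\mathfrak c$ with $\zeta_\alpha(\eta)>0$. Transversality passes to smaller $\iota$-invariant sets, so we may assume $\theta=\{\alpha,\iota\alpha\}$.

Let $N^\pm$ be the unipotent groups of the positive and negative roots. Define four connected unipotent groups by their sets of roots:
$$N_1:\ \beta>0,\ \beta(\eta)<0;\qquad N_2:\ \beta<0,\ \beta(\eta)<0;$$
$$N_3:\ \beta>0,\ \beta(\eta)>0;\qquad U:\ \beta<0,\ \beta(\eta)>0.$$

**Lemma 2.1.** *Suppose $g_n\to g$ and $h_n\to h$ in $G$, with $gx_-,hx_-\in\Lambda$. If $u_n\in U$ and $\gamma_n=g_nu_nh_n^{-1}\in\Gamma$, then $(\gamma_n)$ is bounded.*

*Proof.* Take an irreducible real representation $V$ whose highest restricted weight $\chi$ is a positive multiple of $\zeta_\alpha$, with one-dimensional highest weight space $\mathbb Rv_+$ (see [GGKW, §3]). Give $V$ a $K$-invariant inner product for which $\mathfrak a$ acts symmetrically, and take $|v_+|=1$.

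The stabilizer of $\mathbb Rv_+$ is $P_\theta$, so we may regard flags as lines in $V$. The vector $v_-=w_0v_+$ has weight $-\chi$. A flag transverse to $x_-$ lies in $N^-x_+$, so its line is not orthogonal to $v_+$.

Suppose that $\gamma_n\to\infty$ along a subsequence. Write $u_n=k_ne^{H_n}l_n$ with $H_n=\mu(u_n)$, and assume $k_n\to k$ and $l_n\to l$. The differences $H_n-\mu(\gamma_n)$ are bounded, so the roots in $\theta$ tend to infinity on $H_n$. Hence $\|u_n\|\to\infty$ and
$$u_n/\|u_n\|\longrightarrow T,\qquad Tv=\langle lv,v_+\rangle\,kv_+.$$
The normalized operators $\gamma_n$ converge to a multiple of $gTh^{-1}$. Therefore $gkx_+\in\Lambda$.

Since $u_n\in N^-$, we have $\langle u_nv,v_+\rangle=\langle v,v_+\rangle$ for all $v$. Dividing by $\|u_n\|$ gives $kv_+\perp v_+$. So the limit points $gkx_+$ and $gx_-$ are not transverse, and they must be equal. Thus $kv_+=\pm v_-$.

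The normalized operators $u_n^{-1}$ converge to an operator with image $\mathbb Rl^{-1}v_-$. The same argument, applied to $\gamma_n^{-1}=h_nu_n^{-1}g_n^{-1}$, gives $lx_-=x_-$. The stabilizer of $x_-$ in $K$ lies in $L_\theta$, so $lv_+=\pm v_+$. It follows that $Tv_+=\pm v_-$.

On the other hand, $Uv_+$ lies in the sum of the weight spaces $V_\nu$ with $\nu(\eta)\ge\chi(\eta)>0$. This closed subspace contains $Tv_+$. It does not contain $v_-$, whose weight is negative on $\eta$. This is a contradiction. ∎

We now pack sets into $G/P_\eta$, where $P_\eta$ is the minimal parabolic subgroup of the chamber $\mathfrak c$. Put $P'=Z_K(\mathfrak a)\exp(\mathfrak a)N_3$. Multiplication $U\times P'\to P_\eta$ is a diffeomorphism, and $N_1\times N_2\to G/P_\eta$ is an open embedding.

Fix compact neighbourhoods $O_j$ of the identity in $N_j$, for $j=1,2$, and set
$$Q_H=O_1\,e^HO_2e^{-H},\qquad H\in\mathfrak a^+.$$
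These sets lie in a fixed compact subset of $N_1N_2$. On that subset the $K$-invariant probability measure of $G/P_\eta$ is comparable to the product of the Haar measures. Therefore
$$\operatorname{vol}(Q_HP_\eta)\ \ge\ c\exp\Big(-\sum_{\beta>0,\ \beta(\eta)>0}m_\beta\beta(H)\Big)=c\,e^{-(\rho+\rho_{\mathfrak c})(H)}.\tag{1}$$
For $|\mu(\gamma)-H|\le1$, put $T_{\gamma,H}=k_\gamma Q_HP_\eta\subset G/P_\eta$.

**Lemma 2.2.** *There is a finite set $S\subset\Gamma$, independent of $H$, such that $T_{\gamma_1,H}\cap T_{\gamma_2,H}\neq\emptyset$ implies $\gamma_1^{-1}\gamma_2\in S$.*

*Proof.* Otherwise there is a sequence of such triples $(\gamma_1,\gamma_2,H)$ with $\gamma_1^{-1}\gamma_2\to\infty$. We suppress the index and pass to subsequences freely. Necessarily $H\to\infty$. So $\gamma_1,\gamma_2\to\infty$, and the roots in $\theta$ tend to infinity on $H$.

Write $\gamma_j=k_je^Hc_j$, where $k_j=k_{\gamma_j}$ and $c_j=e^{\mu(\gamma_j)-H}l_{\gamma_j}$ is bounded. The Cartan decomposition of $\gamma_j^{-1}$ shows that $c_j^{-1}x_-=l_{\gamma_j}^{-1}x_-$ converges to a point of $\Lambda$.

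The intersection gives $q_1,q_2\in Q_H$ with $q_1^{-1}k_1^{-1}k_2q_2\in P_\eta$. This element is bounded, so it equals $up$ with $u\in U$ and $p\in P'$ both bounded. Writing $y^H=e^{-H}ye^H$, we obtain
$$\gamma_1^{-1}\gamma_2=\big(c_1^{-1}q_1^H\big)\;u^H\;\big(c_2^{-1}q_2^H(p^H)^{-1}\big)^{-1}.$$

If $y\in N^+$ is bounded, then $y^H$ is bounded and its limit points lie in $L_\theta$. Also $q_j^H\in O_1^HO_2$, with $O_2\subset N^-$. Hence $q_1^H$, $q_2^H$ and $p^H$ are bounded, and their limit points fix $x_-$.

The two bracketed factors therefore converge to elements that send $x_-$ into $\Lambda$. Since $u^H\in U$, this contradicts Lemma 2.1. ∎

For fixed $H$, each point lies in at most $\#S$ of the sets $T_{\gamma,H}$. Their volumes therefore sum to at most $\#S$, and (1) proves Theorem A. ∎

## 3. Root combinatorics and the gap

Set $\kappa(H)=\max\{-\rho_{\mathfrak c}(H):\mathfrak c\text{ admissible}\}$. This function is Lipschitz, and Theorem A says that $n_\Gamma\le Ce^{\rho-\kappa}$.

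Let $\theta$ be non-exceptional. Then some nonnegative combination $\zeta\ne0$ of the $\zeta_\alpha$, $\alpha\in\theta$, is not proportional to a root. Call an open chamber *cut* if it meets $\zeta^\perp$. If $\mathfrak c$ is cut, then both $\mathfrak c$ and $-\mathfrak c$ are admissible. Put
$$\mathfrak e=\operatorname{span}\{\rho_{\mathfrak c}:\mathfrak c\text{ cut}\}.$$
Since $\rho_{-\mathfrak c}=-\rho_{\mathfrak c}$,
$$\kappa(H)\ge\max_{\mathfrak c\text{ cut}}|\rho_{\mathfrak c}(H)|\ge c\operatorname{dist}(H,\mathfrak e^\perp),\tag{2}$$
with $c>0$ independent of $\Gamma$.

**Lemma 3.1.** *Let $\beta$ be a root, let $Q=\operatorname{span}(\zeta,\beta)$, and let $0\ne v\in Q\cap\zeta^\perp$. Then*
$$\sigma_Q:=\sum_{\beta'\in\Sigma\cap Q,\ \beta'(v)>0}m_{\beta'}\beta'$$
*belongs to $\mathfrak e$ and is not a multiple of $\zeta$. Consequently $\mathfrak e+\mathbb R\zeta=\mathfrak a$. If $Q$ is not spanned by roots, then $\beta\in\mathfrak e$.*

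*Proof.* No root in $Q$ vanishes at $v$, since such a root would be proportional to $\zeta$. Choose $y\in Q^\perp$ at which no root outside $Q$ vanishes. For small $t>0$, the points $y\pm tv$ lie in cut chambers $\mathfrak c_\pm$, and $\rho_{\mathfrak c_+}-\rho_{\mathfrak c_-}=\sigma_Q$.

Since $\sigma_Q(v)>0$, the vectors $\sigma_Q$ and $\zeta$ span $Q$. Thus every root lies in $\mathfrak e+\mathbb R\zeta$. If $Q$ is not spanned by roots, then $\sigma_Q$ is a nonzero multiple of $\beta$. ∎

So $\dim\mathfrak e^\perp\le1$. For every non-exceptional $\theta$ there is therefore a line $\ell\subset\mathfrak a$ with
$$\kappa(H)\ge c\operatorname{dist}(H,\ell).\tag{3}$$

**Proof of Theorem B(2).** By (2), it suffices to choose $\zeta$ so that $\mathfrak e=\mathfrak a$.

*At least three orbits.* A generic $\zeta$ lies in no plane spanned by roots. By Lemma 3.1, every root lies in $\mathfrak e$.

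From now on $\Sigma$ is irreducible and $r\ge3$.

*Two orbits.* The $\zeta_\alpha$, $\alpha\in\theta$, span a plane $Q_0$. A generic $\zeta$ lies in no plane spanned by roots other than possibly $Q_0$. So $\mathfrak e$ contains $\mathfrak e'=\operatorname{span}(\Sigma\setminus Q_0)\ne0$.

Let $\beta'$ be a root outside $\mathfrak e'$, so that $\beta'\in Q_0$. For any root $\beta\notin Q_0$, both $\beta$ and its reflection $s_{\beta'}\beta$ lie outside $Q_0$, hence in $\mathfrak e'$. This forces $\beta'\perp\beta$. Thus every root lies in $\mathfrak e'$ or is orthogonal to it, and irreducibility gives $\mathfrak e'=\mathfrak a$.

*One orbit.* Here $\zeta$ is a multiple of $\zeta_\alpha$. Suppose $\mathfrak e\ne\mathfrak a$. By Lemma 3.1, $\mathfrak e$ has a unique normal vector $H$ with $\zeta(H)=1$. The involution $\iota$ and the reflections in $\Pi\setminus\theta$ preserve $\zeta$ and $\mathfrak e$, so they fix $H$. Their common fixed space is $\mathbb R\zeta$, so $\mathfrak e=\zeta^\perp$. Lemma 3.1 now gives:

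> (∗) For every root $\beta\not\perp\zeta$, the plane $Q=\operatorname{span}(\zeta,\beta)$ is spanned by roots, and $\sigma_Q\perp\zeta$.

We show that (∗) forces case (i) or (ii).

- **Types $A,D,E$.** All multiplicities are equal. Normalize roots to have squared length $2$, and apply (∗) to $\beta=\alpha$. The system $\Sigma\cap Q$ is $A_1\times A_1$ or $A_2$. The condition $\sigma_Q\perp\zeta$ makes the angle between $\alpha$ and $\zeta$ equal to $45^\circ$ or $30^\circ$, respectively.

  Scale $\zeta$ to be $\sum_{\alpha'\in\theta}\omega_{\alpha'}$. Then $\langle\alpha,\zeta\rangle=1$, so $|\zeta|\le1$, and the highest root pairs with $\zeta$ to give less than $2$. Thus $\theta=\{\alpha\}$ and $\omega_\alpha$ is minuscule and $\iota$-fixed. Such weights have squared length $k/2$ in $A_{2k-1}$, $1$ for the vector node of $D_r$, $k/2$ for the half-spin nodes of $D_{2k}$, and $3/2$ in $E_7$. Only case (i) remains.

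- **Types $B,C,BC$.** We may take $\zeta=e_1+\dots+e_k$ with $k\ge3$. Roots have at most two nonzero coordinates. Hence (∗) fails for $\beta\in\mathbb Re_1$ if $k\ge4$, and for $\beta=e_1-e_4$ if $k=3<r$.

  If $k=r=3$, take $\beta\in\mathbb Re_1$. Up to sign,
  $$\sigma_Q=(m_{e_1}+2m_{2e_1})e_1-m_{e_2+e_3}(e_2+e_3).$$
  This is orthogonal to $\zeta$ exactly when $m_{e_1}+2m_{2e_1}=2m_{e_2+e_3}$, which is case (ii).

- **Type $F_4$.** We may take $\zeta=(2,1,1,0)$ or $(3,1,1,1)$. The nonzero coordinates of any root have equal absolute values. So (∗) fails for $\beta=e_2$. ∎

## 4. Proof of Theorem B(1)

Let $\pi$ be the right regular representation on $L^2(\Gamma\backslash G)$. We first convert counting into decay of matrix coefficients; compare [LWW].

**Lemma 4.1.** *For $f\in C_c(\Gamma\backslash G)$, we have $|\langle\pi(g)f,f\rangle|\le C_f\,e^{-(\rho+\kappa)(\mu(g))}$.*

*Proof.* Put $H=\mu(g)$, $G_R=\{y:|\mu(y)|\le R\}$ and $J_R(y)=\operatorname{vol}(yG_Rg\cap G_R)$. Unfolding bounds the coefficient by $C\sum_\gamma J_R(\gamma)$, for some $R$ depending on $f$. Only elements with $|\mu(\gamma^{-1})-H|\le2R$ contribute, and there are $O(e^{(\rho-\kappa)(H)})$ of them.

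We have $J_{R+1}\ge J_R(\gamma)$ on $G_1\gamma G_1$. By the Cartan integration formula, this set has volume at least $ce^{2\rho(H)}$ for each contributing $\gamma$. By Fubini, $\int_GJ_{R+1}=\operatorname{vol}(G_{R+1})^2$. Hence $J_R(\gamma)\le Ce^{-2\rho(H)}$. ∎

By (3), $\kappa\ge0$, so these coefficients lie in $L^{2+\delta}(G)$ for all $\delta>0$. By [CHH], $\pi$ is tempered.

For bi-$K$-invariant $k\in L^1(G)$, let $\hat k$ be its spherical transform. It is the Euclidean Fourier transform of the Abel transform $\mathcal Ak$. Temperedness gives $\|\pi(k)\|\le\sup_{\mathfrak a^*}|\hat k|$. So each $f\in C_c(M)$ has a finite positive $W$-invariant measure $\nu_f$ on $\mathfrak a^*$ with
$$\langle\pi(k)f,f\rangle=\int\hat k\,d\nu_f.$$
Taking $k$ to be the heat kernel shows that the spectral measure of $\Delta$ at $f$ is the image of $\nu_f$ under $|\lambda|^2+|\rho|^2$.

Fix a radial function $\psi\in C_c^\infty(\mathfrak a)$, supported in the unit ball, with $\hat\psi>0$. A convolution square multiplied by a Gaussian will do. Put $\nu=\hat\psi\,\nu_f$, which has the same null sets as $\nu_f$. Let $L=W\ell$, with $\ell$ as in (3).

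**Lemma 4.2.** *For every $p$, the Fourier transform of $\nu$ satisfies*
$$|\hat\nu(Y)|\le C_p(1+\operatorname{dist}(Y,L))^{-p}.\tag{4}$$

*Proof.* We may assume $Y\in\mathfrak a^+$. We use Anker's support theorem [An]: for compact convex $W$-invariant $\Omega\subset\mathfrak a$, the Abel transform identifies smooth bi-$K$-invariant functions supported in $K\exp(\Omega)K$ with smooth $W$-invariant functions supported in $\Omega$.

Define $k_Y$ by $\mathcal Ak_Y=|W|^{-1}\sum_w\psi(\cdot-wY)$. Then
$$\hat\nu(Y)=\int_Gk_Y(g)\langle\pi(g)f,f\rangle\,dg.\tag{5}$$
We claim that, uniformly in $Y$,
$$\|k_Y\mathbf 1_{\{|\mu-Y|\ge s\}}\|_{2}\le C_p(1+s)^{-p}.\tag{6}$$
For bounded $s$ this follows from the Plancherel theorem.

On the support of $k_Y$, every fundamental weight satisfies $\omega(\mu)\le\omega(Y)+|\omega|$. So if $|\mu-Y|\ge s$ there and $s$ is large, some fundamental weight satisfies $\omega(\mu)\le\omega(Y)-cs$. It therefore suffices to estimate
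$$h=k_Y\mathbf 1_{\{\omega(\mu)\le\omega(Y)-cs\}}.$$
By Kostant's convexity theorem, $\mathcal Ah$ is supported where $\max_w\omega(wH)\le\omega(Y)-cs$. This set has distance at least $c's$ from $WY$.

Let $\varpi$ be the product of the indivisible positive roots. The Gindikin–Karpelevich formula gives $|\mathbf c|^{-2}=\varpi^2a$. Here $a$ is smooth, all its derivatives grow at most polynomially, and $a\ge c(1+|\lambda|)^{-2q}$ for some integer $q\geq0$. Hence the distribution $u=\varpi(-i\partial)\mathcal Ah$ satisfies $\|u\|_{H^{-q}}\le C\|h\|_2$. Moreover,
$$\|h\|_2^2=\langle k_Y,h\rangle=|W|^{-1}\int_{\mathfrak a^*}(\varpi a\hat k_Y)\,\overline{\hat u}\,d\lambda.$$

The inverse Fourier transform of $\varpi a\hat k_Y$ is an average of translates, by the points $wY$, of one fixed Schwartz function. Since $u$ is supported at distance at least $c's$ from these points, the integral is $O(s^{-p}\|h\|_2)$. This proves (6).

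Cover $\mathfrak a^+$ by unit balls centred on a uniformly discrete subset of $\mathfrak a^+$. By Lemma 4.1, the coefficient in (5) has $L^2$-norm $O(e^{-\kappa(H)})$ on $\{|\mu-H|\le1\}$. Cauchy–Schwarz, (6) and (3) give
$$|\hat\nu(Y)|\le C_p\sum_H(1+|H-Y|)^{-p}e^{-c\operatorname{dist}(H,\ell)},$$
where the sum is over the centres. Since $p$ is arbitrary, (4) follows. ∎

**Lemma 4.3.** *Let $L$ be a finite union of lines through $0$ in $\mathbb R^r$, with $r\ge2$. If a finite positive measure $\nu$ satisfies (4), then its image under $|\lambda|^2$ is absolutely continuous.*

*Proof.* First let $\phi\in C_c^\infty(\mathbb R^r\setminus L)$. Then
$$\int\phi\, e^{it|\lambda|^2}d\nu=(2\pi)^{-r}\int\hat\nu(Y)\Big(\int\phi(\lambda)e^{i(t|\lambda|^2+\lambda\cdot Y)}d\lambda\Big)dY.$$
By homogeneity and compactness,
$$|2t\lambda+Y|+\operatorname{dist}(Y,L)\ge2c(|t|+|Y|)\qquad(\lambda\in\operatorname{supp}\phi).$$
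Where $\operatorname{dist}(Y,L)\le c(|t|+|Y|)$, integration by parts shows that the inner integral decays rapidly in $(t,Y)$. Elsewhere $\hat\nu(Y)$ does. So the image of $\phi\nu$ has a smooth density. It follows that the image of $\nu|_{\mathbb R^r\setminus L}$ is absolutely continuous.

Now let $\ell_1\subset L$ be a line and let $Y\in\ell_1$. By dominated convergence, $\widehat{\nu|_{\ell_1}}(Y)$ is the limit, as $R\to\infty$, of the averages of $\hat\nu(Y+Z)$ over $\{Z\in\ell_1^\perp:|Z|\le R\}$.

Consider any line $\ell_2\subset L$. If $\ell_2\subset\ell_1^\perp$, then $\operatorname{dist}(Y+Z,\ell_2)\ge|Y|$. Otherwise this distance tends to infinity with $|Z|$. So (4) gives $|\widehat{\nu|_{\ell_1}}(Y)|\le C_p(1+|Y|)^{-p}$. Thus $\nu|_{\ell_1}$ has a density on $\ell_1$, and its image is absolutely continuous too. ∎

Since $C_c(M)$ is dense in $L^2(M)$, Theorem B(1) follows. ∎

The mass on $L$ can be nonzero. Take a cocompact lattice in the diagonal of $G_0\times G_0$, with $G_0$ of rank one. Then $\pi$ contains the two-sided regular representation $L^2(G_0)$, whose spherical spectrum lies on $\lambda_1=\pm\lambda_2$. So the Plancherel formula of Theorem C can fail without a gap, although $\Delta$ remains absolutely continuous.

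## 5. Proof of Theorem C

We use the following facts from [H1, H2].

- The bracket $A(x,b)$ is $1$-Lipschitz in $x$ and real analytic in $b$. It satisfies $A(gx,gb)=A(x,b)+A(go,gb)$ and $d(g^{-1}b)/db=e^{2\rho(A(go,b))}$.
- We have $\varphi_0(e^H)\le C(1+|H|)^de^{-\rho(H)}$ on $\mathfrak a^+$, for some $d$.
- For $h\in C_c^\infty(X)$, we have $h(x)=\int_{\mathfrak a^+}\int_X\varphi_\lambda(x,y)h(y)\,dy\,dm(\lambda)$.
- For real $\lambda$, the Poisson transform $v\mapsto\int_Be_{\lambda,b}\,v(b)\,db$ is injective on $L^2(B)$. Smoothing by $K$ shows that it is also injective on $L^1(B)$.

**(1)** For $\delta<\varepsilon$, the gap gives
$$\int_B\sum_\gamma e^{\delta|\mu(\gamma)|}e_{0,b}(\gamma o)\,db=\sum_\gamma e^{\delta|\mu(\gamma)|}\varphi_0(\gamma)<\infty.\tag{7}$$
Together with the Lipschitz property, this proves both convergence statements. The convergence is locally uniform in $x,y$ and uniform on $|\operatorname{Im}\lambda|\le\delta$.

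In particular, for almost every $b$ the function $\gamma\mapsto e_{0,b}(\gamma o)$ attains a maximum. If $x\ne y$, the analytic function $\rho(A(x,\cdot)-A(y,\cdot))$ is not identically zero, as one sees by evaluating it at a chamber containing the direction from $y$ to $x$. Since $B$ is connected and $\Gamma$ acts freely on $X$, the maximizer is unique almost everywhere.

Let $D$ be the set where the unique maximizer is the identity. By the cocycle identity, the sets $\gamma D$ partition $B$ up to a null set.

**(2)** Let $\lambda$ be real. The transformation rules give
$$\int_De_{\lambda,b}(\gamma x)\overline{e_{\lambda,b}(\gamma y)}\,db=\int_{\gamma^{-1}D}e_{\lambda,b}(x)\overline{e_{\lambda,b}(y)}\,db.$$
Expanding both Eisenstein series, we obtain
$$\int_DE_\lambda(x,b)\overline{E_\lambda(y,b)}\,db=\Phi_\lambda(x,y).\tag{8}$$
For $\lambda=0$ all terms are positive, and that case justifies the rearrangement for every real $\lambda$.

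Write $f\in C_c^\infty(M)$ as $\sum_\gamma h\circ\gamma$ with $h\in C_c^\infty(X)$. Moving powers of the Laplacian onto $h$ gives
$$\Big|\int_X\varphi_\lambda(\gamma x,y)h(y)\,dy\Big|\le C_p(1+|\lambda|)^{-p}\varphi_0(\gamma x,o).$$
By (7) we may sum the inversion formula over $\Gamma$:
$$f(x)=\int_{\mathfrak a^+}\int_M\Phi_\lambda(x,y)f(y)\,dy\,dm(\lambda).$$
Pairing with $f$ and using (8) shows that $\mathcal F$ is an isometry. It diagonalizes the invariant differential operators because $E_\lambda(\cdot,b)$ is a joint eigenfunction. For the same reason, $\mathcal F(f*k)=\hat k\,\mathcal Ff$ for $k\in C_c^\infty(K\backslash G/K)$.

To prove surjectivity, we first show that for $v\in L^2(D)$ and real $\lambda$,
$$\int_DE_\lambda(x,b)v(b)\,db=0\ \text{ for all }x\quad\Longrightarrow\quad v=0.\tag{9}$$
Push the measure $e_{\lambda,b}(\gamma o)v(b)\,db$ forward from $D$ by $\gamma^{-1}$, and sum over $\gamma$. The result has a density $\tilde v$ with $\tilde v|_D=v$ and
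$$\|\tilde v\|_{L^1(B)}=\int_DE_0(o,b)|v(b)|\,db\le\Phi_0(o,o)^{1/2}\|v\|_2.$$
By the cocycle identity, the integral in (9) is the Poisson transform of $\tilde v$. So it is continuous in $x$, and injectivity gives (9).

Now let $v(\lambda,b)$ be orthogonal to the range of $\mathcal F$. The functions $\hat k$ are uniformly dense in $C_0(\mathfrak a^+)$. So for each $f\in C_c^\infty(M)$, we have $\langle v(\lambda,\cdot),\mathcal Ff(\lambda,\cdot)\rangle=0$ for almost every $\lambda$. Using a countable dense family of test functions $f$, we see that $v(\lambda,\cdot)$ satisfies the hypothesis of (9) for almost every $\lambda$. Hence $v=0$.

**(3)** By (9), the functions $E_\lambda(x,\cdot)$ span a dense subspace of $L^2(D)$, and so do the functions $E_{w\lambda}(x,\cdot)$. By (8) and the identity $\Phi_{w\lambda}=\Phi_\lambda$, the two families have the same inner products. This defines $S_w(\lambda)$ uniquely.

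**(4)** The function $(\mathbf c(\lambda)\mathbf c(-\lambda))^{-1}$ is holomorphic and polynomially bounded on some tube $|\operatorname{Im}\lambda|<\varepsilon_X$. With $d\lambda=t^{r-1}dt\,d\xi$ in polar coordinates, set
$$I(t)=\frac1{|W|}\int_{S^{r-1}}\frac{\iint\Phi_{t\xi}(x,y)f_1(y)\overline{f_2(x)}\,dx\,dy}{\mathbf c(t\xi)\,\mathbf c(-t\xi)}\,d\xi.$$
This function is even and holomorphic for $|\operatorname{Im}t|<\varepsilon'$. Moving powers of $\Delta$ onto $f_1$ shows that it decays rapidly in smaller strips. By part (2),
$$\langle(\Delta-|\rho|^2-z^2)^{-1}f_1,f_2\rangle=\int_0^\infty\frac{t^{r-1}I(t)}{t^2-z^2}\,dt.$$
For $\pm\operatorname{Re}z>0$, deform the contour to $0\to\mp i\delta\to\mp i\delta+\infty$, with any $\delta<\varepsilon'$. This gives the continuation to the slit half-plane.

If $r$ is odd, the integral equals $\frac12\int_{\mathbb R}t^{r-2}I(t)(t-z)^{-1}dt$, and the whole contour can be moved down. ∎

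## 6. Proof of Theorem D

We first continue a Poincaré series with arbitrary base points. For related continuation results, proved microlocally, see [GLW].

For each $\alpha\in\Pi$, choose a Euclidean representation $V_\alpha$ as in §2, now with highest weight $\chi_\alpha$ a positive multiple of $\omega_\alpha$. For $s=\sum s_\alpha\chi_\alpha\in\mathfrak a^*_{\mathbb C}$, put
$$\mathcal N_s(g)=\prod_\alpha\|g\|_{\mathrm{HS}(V_\alpha)}^{-s_\alpha},\qquad Z(s;g,h)=\sum_\gamma\mathcal N_s(g^{-1}\gamma h).$$
Since $|\mathcal N_s(g)|\asymp e^{-\operatorname{Re}s(\mu(g))}$, the region of absolute convergence is a convex tube.

**Lemma 6.1.** *The function $Z(s;g,h)$ continues meromorphically to $\mathfrak a^*_{\mathbb C}$, with local denominators independent of $g,h$.*

*Proof.* In each $V_\alpha$, the Anosov property gives the following estimates for singular values and operator norms [BPS, §2 and Appendix A]:
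$$\frac{\sigma_2(\gamma)}{\sigma_1(\gamma)}\le Ce^{-c|\gamma|},\qquad \|\gamma\gamma_0\|\ge c\|\gamma\|\|\gamma_0\|\ \text{ if }|\gamma\gamma_0|=|\gamma|+|\gamma_0|.\tag{10}$$

A hyperbolic group has a geodesic automaton [Ep]. This is a finite directed graph with edges labelled by generators. Paths $a_1,\dots,a_n$ from its initial vertex correspond bijectively to elements $\gamma=a_n\cdots a_1$, and $|\gamma|=n$. We may assume that every vertex is reachable. Let $j(\gamma)$ be the final vertex of the path of $\gamma$.

For a tuple $q=(q_\alpha)$ of complex symmetric matrices on the spaces $V_\alpha$, set
$$g\cdot q=\Big(\frac{gq_\alpha g^T}{\operatorname{tr}(gq_\alpha g^T)}\Big)_\alpha,\qquad t_s(g,q)=\prod_\alpha\operatorname{tr}(gq_\alpha g^T)^{-s_\alpha/2},$$
whenever the traces have positive real part. Then $\mathcal N_s(g)=t_s(g,\mathrm{Id})$. On real positive definite tuples,
$$t_s(gg',q)=t_s(g,g'\cdot q)\,t_s(g',q).$$

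Let $Y_j=\{\gamma_0\cdot\mathrm{Id}:j(\gamma_0)=j\}$, and let $Y_j^\delta$ be its open complex $\delta$-neighbourhood. These sets are bounded. By the second estimate in (10), there are $\delta,c>0$ such that
$$\operatorname{Re}\operatorname{tr}(\gamma q_\alpha\gamma^T)\ge c\|\gamma\|^2\tag{11}$$
for all $q\in Y_j^\delta$ and every path $\gamma$ starting at $j$.

By the first estimate in (10), $\gamma/\|\gamma\|$ is exponentially close to an operator of rank one. Together with (11), this gives
$$\gamma\cdot q=p_\gamma+O(e^{-c|\gamma|})\qquad(q\in Y_j^\delta),\tag{12}$$
where $p_\gamma$ is the tuple of orthogonal projections onto the images of those rank one operators. Estimate (12) also holds uniformly for $q$ in any compact set of real positive definite tuples.

Choose $n$ so large that every path of length $n$ from $j$ to $j'$ maps $Y_j^\delta$ into $Y_{j'}^{\delta/2}$. This is possible by (12), since the path maps $Y_j$ into $Y_{j'}$. We may also assume that the right side of (11) is at least $2$ for these paths. On the space $\bigoplus_jH^\infty(Y_j^\delta)$ of bounded holomorphic functions, define
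$$(\mathcal L_su)_j(q)=\sum_{\substack{\gamma:\,j\to j'\\ \text{of length }n}}t_s(\gamma,q)\,u_{j'}(\gamma\cdot q).$$
This operator is entire in $s$ and compact by Montel's theorem. Its norm is less than one when all $s_\alpha$ are real and large. By the analytic Fredholm theorem in several variables [ZKKP], $(1-\mathcal L_s)^{-1}$ is meromorphic on $\mathfrak a^*_{\mathbb C}$.

Let $g,h$ range over a compact set. By (12), the following two statements hold for a sufficiently large integer $k$. First, $(\gamma_0h)\cdot\mathrm{Id}\in Y^\delta_{j(\gamma_0)}$ whenever $|\gamma_0|\ge kn$. Second, the functions
$$(u_s)_j(q)=\sum_{\substack{\gamma\text{ starting at }j\\ \text{of length }kn}}t_s(\gamma,q)\,t_s(g^{-1},\gamma\cdot q)$$
belong to $H^\infty(Y_j^\delta)$ and are entire in $s$.

Near large real $s$, the cocycle identity and the Neumann series give
$$Z(s;g,h)=\sum_{|\gamma|<2kn}\mathcal N_s(g^{-1}\gamma h)+\sum_{kn\le|\gamma_0|<(k+1)n}\mathcal N_s(\gamma_0h)\,\big[(1-\mathcal L_s)^{-1}u_s\big]_{j(\gamma_0)}\big((\gamma_0h)\cdot\mathrm{Id}\big).$$
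Both sums are finite, and $\mathcal L_s$ does not depend on $g,h$. ∎

**Proof of Theorem D.** Put $z=(e^{-\alpha(H)})_{\alpha\in\Pi}$. For regular $H\in\mathfrak a^+$, Harish-Chandra's expansion reads
$$\varphi_\lambda(e^H)=\sum_{w\in W}\mathbf c(w\lambda)\,e^{(iw\lambda-\rho)(H)}F(w\lambda,z).$$
On any bounded set of $\lambda$, multiplication by a suitable nonzero polynomial in $\lambda$ makes $F$ holomorphic in $(\lambda,z)$ for $z$ near $0$ [H1, Ch. IV, §5].

The weight decompositions of the $V_\alpha$ give
$$\mathcal N_s(e^H)=e^{-s(H)}\prod_\alpha(1+R_\alpha(z))^{-s_\alpha/2},$$
where the $R_\alpha$ are polynomials vanishing at $0$. So for a nonnegative integer combination $\tau$ of simple roots,
$$\mathcal N_{s+\tau}(e^H)=e^{-s(H)}z^\tau(1+O(|z|)).$$
Matching Taylor coefficients in order of height, we obtain meromorphic functions $a_\tau$ such that, for every $J$,
$$\varphi_\lambda(e^H)=\sum_{w}\ \sum_{\operatorname{ht}\tau<J}a_\tau(w\lambda)\,\mathcal N_{\rho-iw\lambda+\tau}(e^H)+O\big(e^{|\operatorname{Im}\lambda||H|}|z|^J\big).\tag{13}$$
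After clearing a denominator depending only on $\lambda$, the error is holomorphic in $\lambda$. Its bound is then uniform for bounded $\lambda$ and small $z$.

Take $H=\mu(g^{-1}\gamma h)$, with $g,h$ in a compact set. The Borel Anosov condition gives $|z|\le Ce^{-c|\gamma|}$, and also $|H|\le c'|\gamma|+C$. Here $c,c'$ depend only on $\Gamma$. So (13) applies to all but finitely many $\gamma$, and the remaining spherical functions are entire in $\lambda$.

On any given ball in $\mathfrak a^*_{\mathbb C}$, the errors are summable over $\Gamma$ once $J$ is large. Up to finitely many terms, the main terms sum to a finite combination of the series $Z(\rho-iw\lambda+\tau;g,h)$. These converge absolutely for $|\operatorname{Im}\lambda|<\varepsilon$ because of the gap, and Lemma 6.1 continues them. This proves the meromorphic continuation of $\Phi_\lambda(ho,go)$.

The $W$-invariance persists by the identity theorem. Theorem C(1) excludes poles in the tube $|\operatorname{Im}\lambda|<\varepsilon$.

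Finally, $t\mapsto\Phi_{it\rho}(o,o)$ is the two-sided Laplace transform of a positive measure. If $\Gamma$ is infinite, it diverges at $t=1$, because $\varphi_{i\rho}=1$. By Landau's theorem it has a singularity at some $t\in(0,1]$. So the polar set is nonempty. ∎
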